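\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\w}{\omega}
\newcommand{\ls}{\lesssim}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Energy-critical NLS on the ball]{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation on the three-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing quintic nonlinear Schr\"odinger equation on the unit ball of $\R^3$, with Dirichlet boundary condition, is globally well-posed in $H^1_0$. The data may be large and need no symmetry. The proof combines new scale-invariant linear and multilinear Strichartz estimates on the ball with a comparison between concentrating solutions and solutions on $\R^3$ or on a half-space.
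\end{abstract}

\maketitle

\section{Introduction}

Let $\BB=\{x\in\R^3:|x|<1\}$ and let $\Delta$ be its Dirichlet Laplacian. We study the quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=F(u):=|u|^4u,\qquad u|_{\partial\BB}=0,\qquad u(0)=u_0 .
\end{equation}
Its mass and energy are
\[
M(u)=\int_\BB|u|^2\,dx,\qquad E(u)=\int_\BB\frac12|\nabla u|^2+\frac16|u|^6\,dx .
\]
On $\R^3$ the scaling of the equation preserves $E$, so the problem is energy-critical.

\subsection{The main result}

\begin{thm}[GWP on the ball]\label{main}
For every $u_0\in H^1_0(\BB)$ there is a unique solution $u\in C(\R;H^1_0(\BB))$ of \eqref{NLS} which lies in $Y^1(I)$ for all compact intervals $I$ with $|I|\le1$. It conserves mass and energy, and on every such interval
\[
\|u\|_{Y^1(I)}+\|u\|_{L^{10}(I\times\BB)}\le C(E(u_0)).
\]
For each $T$, the map $u_0\mapsto u$ is Lipschitz from bounded subsets of $H^1_0$ to $C([-T,T];H^1_0)$.
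\end{thm}

The adapted space $Y^1(I)$ is defined in Section \ref{sec:spaces}.

On $\R^3$, global well-posedness and scattering are due to Bourgain \cite{B99} for radial data and to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} in general. On compact manifolds, small data were treated by Herr--Tataru--Tzvetkov \cite{HTT} on $\mathbb T^3$, by Herr \cite{H} on Zoll manifolds and by Herr--Strunk \cite{HS} on $\Sp^1\times\Sp^2$. Ionescu--Pausader \cite{IP} reached large data on $\mathbb T^3$. Their method was carried to $\Sp^3$ by Pausader--Tzvetkov--Wang \cite{PTW} and to $\mathbb T^4$ by Yue \cite{Y}, whose paper is our starting point. Kwak \cite{K} has since treated tori of all higher dimensions.

Much less is known when there is a boundary. Killip--Vi\c{s}an--Zhang \cite{KVZ} solved the problem outside a strictly convex obstacle, where the Euclidean Strichartz estimates hold. Inside a convex domain some of these estimates fail because of whispering gallery modes \cite{I}, and the general estimates of Blair--Smith--Sogge \cite{BSS} lose derivatives relative to scaling. For the cubic equation, Anton \cite{A} treated radial data on $\BB$, and Planchon \cite{P} treated data in $H^s$, $s>1$, on smooth bounded domains. For \eqref{NLS} the radial case is covered by \cite{PTW}; radial waves hit the boundary normally and have an arithmetic spectrum. To our knowledge, without symmetry even local well-posedness of \eqref{NLS} for small $H^1_0$ data was open, on $\BB$ and on every other smooth bounded domain of $\R^3$. Our proof uses separation of variables and does not cover general domains.

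\subsection{The Strichartz estimates}

The idea we take from \cite{IP,Y} is that concentration destroys itself. A solution which concentrates at a point is close to a Euclidean solution. That solution scatters, and an extinction lemma prevents it from refocusing soon. Running this argument requires a critical local theory, which we obtain from the following estimates. Here $P_N$, $N\ge1$ dyadic, are smooth Littlewood--Paley projections for $\sqrt{-\Delta}$.

\begin{thm}[Scale-invariant estimates]\label{str}
There are $p_0<6$ and $\delta>0$ such that, for $p_0\le p\le\infty$ and $N\le M$,
\begin{gather}
\|e^{it\Delta}P_Nf\|_{L^p([0,1]\times\BB)}\ls N^{\frac32-\frac5p}\|f\|_2,\label{Lp}\\
\int_0^1\!\!\int_\BB|e^{it\Delta}P_Nf|^4\,|e^{it\Delta}P_Mg|^2\,dx\,dt\ls\Big(\frac NM+\frac1N\Big)^{\delta}N^4\|f\|_2^4\|g\|_2^2.\label{key}
\end{gather}
\end{thm}

As in Burq--G\'erard--Tzvetkov \cite{BGT} and \cite{HS}, estimates for spherical harmonics reduce matters to sums in two variables, here $t$ and $r=|x|$. Our sums involve Bessel functions and their zeros, and we bound their level sets by two methods.

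For large angular momentum we use $TT^*$ together with Huxley's subdivision of the time interval \cite{Hu}. The kernel is estimated by Poisson summation over the zeros, which produces a sum over reflections in the spirit of Ivanovici--Lebeau--Planchon \cite{ILP}. For small angular momentum the eigenvalues differ by almost exact differences of squares. There we bound the time variance of the local mass. This argument is related to the high--low method \cite{GMW} and uses the truncated divisor function as in Bourgain \cite{B89}.

In the nonlinear part we remove a single bubble as in \cite{B99}, identify it through weak limits as in \cite{K}, and treat the half-space by odd reflection as in \cite{KVZ}.

\subsection{Outline of the paper}
Section 2 describes the eigenfunctions and states a kernel bound and a level set bound. Section 3 derives Theorem \ref{str} from them and sets up the function spaces. Section 4 contains the local theory, Section 5 the Euclidean profiles, and Section 6 the proof of Theorem \ref{main}. The two bounds stated in Section 2 are proved in Sections 7 and 8.

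\section{Eigenfunctions and radial waves}

\subsection{Bessel functions}
Put
\[
h_\nu(x)=i\sqrt{\pi x/2}\,H^{(1)}_\nu(x),\qquad f_\nu(x)=\operatorname{Im}h_\nu(x)=\sqrt{\pi x/2}\,J_\nu(x),
\]
and let $\theta_\nu=\arg h_\nu$ with $\theta_\nu(0+)=0$. Then $\theta_\nu'=|h_\nu|^{-2}$. For $0\le b\le r$ let
\[
\sigma_r(b)=\sqrt{r^2-b^2}-b\arccos(b/r),\qquad\text{so that}\quad\sigma_r'=-\arccos(b/r),\quad\sigma_r''=(r^2-b^2)^{-1/2}.
\]

\begin{lem}\label{bessel}
Fix $c,C>0$ and let $\nu\ge c$.
\begin{enumerate}
\item If $b=\nu/x<1$, $\al=\sqrt{1-b^2}$ and $x\al^3\ge c$, then $h_\nu(x)=\al^{-1/2}e^{i(x\sigma_1(b)+\pi/4)}(1+e(x,b))$, where $|(x\partial_x)^i(\al^2\partial_b)^je|\ls(x\al^3)^{-1}$.
\item If $c\nu\le x\le\nu+C\nu^{1/3}$, then $|(x\partial_x+\nu\partial_\nu)^i(\nu^{1/3}\partial_\nu)^jf_\nu(x)|\ls\nu^{1/6}e^{-c'|\nu-x|\nu^{-1/3}}$.
\item If $x\le\nu$, then $|f_\nu(x)|+|xf_\nu'(x)|\ls(C'x/\nu)^{\nu+1/2}$.
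\end{enumerate}
\end{lem}

\begin{proof}
Part (3) follows from $|J_\nu(x)|\le(x/2)^\nu/\Gamma(\nu+1)$ and the recurrence formulas. Parts (1) and (2) are the classical Debye and transition estimates \cite[Ch.~8]{W}. We recall why they can be differentiated. Let $\Gamma$ be the curve $u+iv(u)$, with $v=\min(u,2)$ for $u\ge0$ and $v=-\frac12\min(|u|,1)$ for $u\le0$. Sommerfeld's integral gives
\[
H^{(1)}_\nu(x)=\frac{e^{ix\sigma_1(b)}}{\pi i}\int_\Gamma\exp\big(x[i\al(\cosh s-1)+b(\sinh s-s)]\big)\,ds .
\]
On $\Gamma$ each of the two terms in the bracket has negative real part comparable to its modulus. Applying $x\partial_x$ or $\al^2\partial_b$ to the exponent does not increase its order of magnitude. So Laplace's method at the scale $(x\al)^{-1/2}$ applies to all these derivatives. For (2), write $J_\nu(x)=\frac1{2\pi i}\int\exp(x(\sinh s-s)+(x-\nu)s)\,ds$ over the right half of $\Gamma$ and its conjugate, both translated by $\nu^{-1/3}$, and differentiate under the integral.
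\end{proof}

A \emph{mode} is a pair $\w=(\nu,n)$ with $\nu=\ell+\frac12$, $\ell\ge0$, $n\ge1$. We attach to it the $n$-th positive zero $z$ of $J_\nu$, so that $\theta_\nu(z)=\pi n$, and the quantities
\[
b=\nu/z,\qquad\al=\sqrt{1-b^2},\qquad k=2n+\ell,\qquad\psi_\w(r)=(2/\theta'_\nu(z))^{1/2}f_\nu(zr).
\]
For fixed $\nu$, the $\psi_\w$ form an orthonormal basis of $L^2(0,1)$ of Dirichlet eigenfunctions of $H_\nu=-\partial_r^2+\ell(\ell+1)r^{-2}$. In polar coordinates $x=r\varpi$,
\begin{equation}\label{expand}
e^{it\Delta}f=\sum_\w e^{-itz^2}r^{-1}\psi_\w(r)Y_\w(\varpi),\qquad\sum_\w\|Y_\w\|^2_{L^2(\Sp^2)}=\|f\|_2^2,
\end{equation}
where $Y_\w$ is a spherical harmonic of degree $\ell$. The gallery modes are those with small $\al$.

It is classical that $z-\nu\gtrsim\nu^{1/3}$, and that $|h_\nu|$ is nonincreasing for $\nu\ge\frac12$ \cite{W}. With Lemma \ref{bessel}(1) this gives $\theta_\nu'(z)\approx\al$, so consecutive zeros are at distance $\approx1/\al$. In particular, for fixed $\nu$ and any interval $Q$, the large sieve inequality gives
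\begin{equation}\label{sieve}
\int_Q\Big|\sum_{n:\,z\approx N}c_ne^{-itz^2}\Big|^2dt\ls(|Q|+N^{-1})\sum|c_n|^2 .
\end{equation}

From now on $N,L\ge1$ and $\rho\le1$ are dyadic, $L\ls N$, and
\[
I_\rho=[\rho/2,\rho],\qquad\tilde I_\rho=[\rho/4,\min(2\rho,1)],\qquad\la=N\rho/L .
\]
Let $z\approx N$ and $\nu\approx L$. Lemma \ref{bessel} gives
\begin{equation}\label{size}
|\psi_\w(r)|+N^{-1}|\psi_\w'(r)|\ls\al^{-1/2}\big(|1-b/r|+\nu^{-2/3}\big)^{-1/4}\qquad(b\ls r\le2),
\end{equation}
and provides $c_0>0$ such that
\begin{equation}\label{forb}
|\psi_\w(r)|+r|\psi'_\w(r)|\ls\la\,4^{-L}\qquad(r\in I_\rho,\ \la<c_0).
\end{equation}
For $\la\gtrsim1$ and $r\in I_\rho$ we deduce
\begin{equation}\label{weyl}
\sum_{z\approx N,\ \nu\approx L,\ \al\le\al_0}|\psi_\w(r)|^2\ls\al_0NL,\qquad\int_{\tilde I_\rho}|\psi_\w|^2+N^{-2}|\psi_\w'|^2\,dr\ls\rho .
\end{equation}
For the first bound, compare the sum in $n$ with an integral in $z$. The second follows from \eqref{size} if $\rho\ll1$, and from the normalization otherwise. Finally, for $\nu\le z/10$, Lemma \ref{bessel}(1) yields
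\begin{equation}\label{zeros}
\frac{\pi k}2=z\big(\sqrt{1-b^2}+b\arcsin b\big)+O(z^{-1}),\qquad z^2=\frac{\pi^2k^2}4-\nu^2+O(1+\nu^4z^{-2}).
\end{equation}
Hence, if $L\ll N$ and $k\approx N$ is fixed, summing \eqref{size} over $\nu\approx L$ gives
\begin{equation}\label{cluster}
\sum_{\w:\ 2n+\ell=k,\ \nu\approx L}|\psi_\w(r)|^2\ls L .
\end{equation}

\subsection{Radial waves}
A \emph{radial wave of type $(N,L)$} is a sum
\[
U(t,r)=\sum_{z\approx N,\ \nu\approx L}a_\w\psi_\w(r)e^{-itz^2},\qquad\sum|a_\w|^2\le1 .
\]
Let $U_\nu$ be the part with a given $\nu$, and put $\mathbf e[U]=\sum_\nu(|U_\nu|^2+N^{-2}|\partial_rU_\nu|^2)$.

\begin{lem}[Flux estimate]\label{flux}
Let $\la\gtrsim1$ and let $Q$ be an interval. Then
\begin{align}
\int_Q\int_{I_\rho}|U|^2&\ls\la\int_{3Q}\int_{\tilde I_\rho}\mathbf e[U]\qquad\text{if }|Q|\ge\rho/N,\label{flux1}\\
\int_Q\int_{I_\rho}|U|^2&\ls\la\rho\,(|Q|+N^{-1}).\label{flux2}
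\end{align}
\end{lem}

\begin{proof}
For $y>0$ let $u(t,r,\varphi)=\sum_\nu e^{i\nu\varphi-y\nu}U_\nu$ and $j=\operatorname{Im}(\bar uu_\varphi)$. Then
\[
\partial_t|u|^2+2\partial_r\operatorname{Im}(\bar uu_r)+2r^{-2}\partial_\varphi j=0,
\]
all terms are $2\pi$-periodic in $\varphi$, and $u=0$ at $r=1$. Let $\chi\ge0$ be a cutoff adapted to $3Q\times\tilde I_\rho$ and equal to $1$ on $Q\times I_\rho$. Multiply by $(\pi-\varphi)\chi$ and integrate, with $\varphi\in[0,2\pi]$. Plancherel's theorem in $\varphi$ gives
\[
\Big|\iint\chi r^{-2}j(t,r,0)\,dr\,dt\Big|\ls e^{-cyL}\Big(\frac L{\rho^2}+\frac N\rho\Big)\int_{3Q}\int_{\tilde I_\rho}\mathbf e[U].
\]
Since $\int_0^\infty j(t,r,0)\,dy=\frac12|U|^2$, this proves \eqref{flux1}. Then \eqref{flux2} follows from \eqref{sieve} and \eqref{weyl}.
\end{proof}

Fix $\chi\in C_c^\infty((0,\infty)^2)$, and a smooth $\chi_0$ which vanishes near $0$ and equals $1$ on $[1,\infty)$. For $N^{-1/3}\ls\al_0\le1$ and $\varphi\in\R$ put
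\[
K=\sum_\w\chi\Big(\frac\nu L,\frac zN\Big)\chi_0\Big(\frac{1-b}{\al_0^2}\Big)e^{i\nu\varphi-itz^2}\psi_\w(r)\psi_\w(r').
\]
When $\al_0$ is a small multiple of $N^{-1/3}$, the factor $\chi_0$ equals $1$ on all these modes.

\begin{lem}[Kernel bound]\label{kernel}
Fix $c>0$ and let $r,r'\in[cL/N,1]$. If $N^{-1}\le|t|\ll1$, then
\begin{equation}\label{K1}
\frac{|K|}{NL}\ls\min\Big(|t|^{3/4},\frac{|t|}{\al_0}\Big)+\frac{\log^2(2L)}L+\big(N^{-2/3}+(N^2|t|)^{-1/2}\big)\log N .
\end{equation}
If $|t|+N^{-1}\ll\al_0^4$, then
\begin{equation}\label{K2}
\frac{|K|}{NL}\ls\al_0^{-1}\big(|t|^{1/2}+(N^2|t|)^{-1/2}\big).
\end{equation}
\end{lem}

Throughout, $\e>0$ is a fixed, sufficiently small number, and the constants in exponents $O(\e)$ are absolute. Suppose $1\ll B\ls N^{1/4+\e}$ and $L\ge B^{2+\e}$. Then \eqref{K1} gives
\begin{equation}\label{K3}
|K|\ll NLB^{-2}\qquad\text{for}\quad t_0\le|t|\le c\max(B^{-8/3},\al_0B^{-2}),
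\end{equation}
where $Nt_0=C(1+B^4N^{-1}\log^2N)\ls B^{O(\e)}$. We use this through the next lemma.

\begin{lem}[Large values]\label{large}
Let $T$ be a linear map from a Hilbert space to functions on $[0,1]\times X$, and let $p\ge2$, $\tau\le1$. Suppose that $T$ has norm at most $D$ into $L^p(Q\times X)$ whenever $|Q|\le t_0$. Suppose also that the kernel of $TT^*$ is bounded by $\frac12B^{-2}$ for $t_0\le|t-t'|\le\tau$. Then $|\{|Ta|\ge1/B\}|\ls\tau^{-1}(DB)^p$ for $\|a\|\le1$.
\end{lem}

\begin{proof}
Let $S$ be the part of this set over a time interval of length $\tau$, and let $h=1_S\,Ta/|Ta|$. Cut that interval into intervals $Q$ of length $t_0$, and $S$ into the corresponding parts $S_Q$. Then
\[
B^{-2}|S|^2\le\|T^*h\|^2\le3D^2\sum_Q|S_Q|^{2/p'}+\tfrac12B^{-2}|S|^2 .
\]
As $2/p'\ge1$, we get $|S|\ls(DB)^p$.
\end{proof}

For a radial wave $U$ of type $(N,L)$, define
\[
W=\frac U{\la_*\sqrt{NL}},\qquad\la_*=\begin{cases}1,&\la\ge c_0,\\ \la,&\la<c_0,\end{cases}\qquad E_B=\{(t,r)\in[0,1]\times I_\rho:|W|\ge1/B\}.
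\]
Let $E_B'$ be the projection of $E_B$ to the time axis. By \eqref{forb} and \eqref{weyl}, $|W|\ls1$ on $I_\rho$.

\begin{prop}[Level sets]\label{level}
Let $p_1=2+4/(1+4\e)<6$. If $\la\ge c_0$, then
\begin{align}
N^3|E_B|+N^2|E_B'|&\ls\la^{10/3}B^{4.7}&&\text{for }1\ls B\ls N^{1/4+\e},\label{lev1}\\
N^3|E_B|&\ls\la^{8/3}B^{p_1}&&\text{for all }B\gtrsim1.\label{lev2}
\end{align}
If $\la<c_0$ and $q>4$, then
\begin{equation}\label{lev3}
\|W\|_{L^q_tL^\infty_r([0,1]\times I_\rho)}\ls_q2^{-L}N^{-2/q}.
\end{equation}
\end{prop}

\section{Strichartz estimates and adapted function spaces}\label{sec:spaces}

We use two known estimates for $L^2$-normalized spherical harmonics on $\Sp^2$, where $Y,Y'$ have degree $\ls L$ and $Y''$ has any degree:
\begin{equation}\label{sph}
\|Y\|_p^p\ls L^{(p-2)/4}\quad(2\le p\le6),\qquad\|YY'Y''\|_2^2\ls L .
\end{equation}
The first is due to Sogge \cite{S} and the second to Burq--G\'erard--Tzvetkov \cite{BGT}. We write $\BB_\rho=\{x:|x|\in I_\rho\}$.

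\subsection{The multilinear estimate}

\begin{lem}\label{Vlem}
Let $M\ge N$ and $V=\sum c_\w\psi_\w e^{-itz^2}$ with $\sum|c_\w|^2\le1$. Suppose that $z\approx M$, that $\nu$ lies in an interval of length $L$, and that $z^2$ lies in an interval of length $N^2$. Let $S\subset[0,1]\times I_\rho$ have time projection $S'$. Then
\begin{equation}\label{V}
\iint_S|V|^2\ls\min\Big\{\rho\log(2N),\ \ M\rho|S|^{2/3},\ \ \Big(1+\frac{N^2}M\Big)\big(L|S|+\rho|S'|\big)\Big\}.
\end{equation}
\end{lem}

\begin{proof}
For the second bound, split $V$ into parts with $\nu\approx L'$, and put $\la'=M\rho/L'$. By \eqref{lev2} and \eqref{lev3} at frequency $M$, the sixth power of the $L^6$ norm of such a part is $\ls(M\rho)^3\min(\la'^3,\la'^{-1/3})$. So $\|V\|_6^2\ls M\rho$, and we apply H\"older's inequality.

For the other two bounds, write $V=V_1+V_2+V_3$ according to whether $\nu\ll M\rho$, $\nu\approx M\rho$ or $\nu\gg M\rho$. In $V_1$ and $V_3$ we have $|\psi_\w|\ls1$ on $I_\rho$, and there are $O(L(1+N^2/M))$ modes. Thus $|V_1|^2+|V_3|^2\ls L(1+N^2/M)$. The time frequencies of $V_2$ lie in an interval of length $N^2$. So Sobolev's inequality in $t$ at the scale $N^{-2}$ and \eqref{flux2} give $\sup_t\int_{I_\rho}|V_2|^2dr\ls\rho(1+N^2/M)$. This proves the third bound.

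The first bound holds for $V_2$ by \eqref{flux2}, and for $V_3$ by \eqref{forb} and \eqref{sieve}. For $V_1$ we integrate $|V_1|^2$ against $\zeta(t)\chi(r)r^{-2}$. Here $\zeta\ge1_{[0,1]}$ is a Schwartz function with compact Fourier support, and $\chi$ is a cutoff adapted to $\tilde I_\rho$. Only pairs of modes with $|z^2-z'^2|\ls1$ contribute. Let $G_{\w\w'}=\int\chi r^{-2}\psi_\w\psi_{\w'}\,dr$. Then $|G_{\w\w'}|\ls1/\rho$, and the identity
\[
(\psi_\w'\psi_{\w'}-\psi_\w\psi'_{\w'})'=\big((\nu^2-\nu'^2)r^{-2}-(z^2-z'^2)\big)\psi_\w\psi_{\w'}
\]
gives $|\nu^2-\nu'^2||G_{\w\w'}|\ls M$. For two modes with $|z^2-z'^2|\ls1$, the first formula in \eqref{zeros} shows that $|\nu^2-\nu'^2|\ls1$ if $k=k'$, and $|\nu^2-\nu'^2|\gtrsim M$ otherwise. So for fixed $\w$, the $O(L)$ relevant values of $\nu'^2$ form clusters of bounded size which are $\gtrsim M$ apart. Hence $\sum_{\w'}|G_{\w\w'}|\ls\rho^{-1}+\log(2L)$, and Schur's test finishes the proof.
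\end{proof}

\begin{proof}[Proof of \eqref{key}]
Put $\gamma=N/M+1/N$ and $R=M/N$. We first claim that, for $W$ as in Proposition \ref{level} and $V$ as in Lemma \ref{Vlem},
\begin{equation}\label{WV}
\int_0^1\!\!\int_{I_\rho}|W|^4|V|^2\ls\frac\rho N\,\gamma^\delta(1+\la)^{2.9}.
\end{equation}
By the first bound in \eqref{V}, the region $|W|\le N^{-1/4-\e}$ contributes $O(\rho N^{-1-3\e})$. For $B\ls N^{1/4+\e}$ put $\mathfrak n=(1+\la)^{10/3}B^{4.7}$. By \eqref{lev1} or \eqref{lev3}, $\la_*^{-1}N^3|E_B|+N^2|E_B'|\ls\mathfrak n$. The other two bounds in \eqref{V} then give
\[
\frac N\rho B^{-4}\iint_{E_B}|V|^2\ls B^{-4}\min(\gamma\mathfrak n,\ R\,\mathfrak n^{2/3}).
\]
If $R\le N$, then $\gamma\approx1/R$. The geometric mean with weights $\frac8{15},\frac7{15}$ bounds the right side by
\[
B^{-4}R^{-1/15}\mathfrak n^{38/45}\ls R^{-1/15}(1+\la)^{2.9}B^{-0.03}.
\]
If $R>N$, the right side is $\ls B^{0.7}(1+\la)^{10/3}N^{-1}\ls(1+\la)^{2.9}N^{-1/3}$, because $\la\le N$. Summing over dyadic $B$ proves \eqref{WV}.

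Now let $v=e^{it\Delta}P_Mg$, and let $u_L=e^{it\Delta}f_L$ be the part of $e^{it\Delta}P_Nf$ with $L/2\le\nu<L$. The function $|u_L|^4$ has angular degree $O(L)$ and time frequencies $O(N^2)$. Cut $v$ into pieces in which $\nu$ and $z^2$ lie in intervals of lengths $L$ and $N^2$. In $\int\zeta(t)\int_{\BB_\rho}|u_L|^4|v|^2$, each piece interacts with $O(1)$ others, so it suffices to treat one piece.

For fixed $\varpi$, apply \eqref{WV} on each unit time interval, with the values $Y_\w(\varpi)$ from \eqref{expand} as coefficients. Then integrate in $\varpi$ by the second estimate in \eqref{sph}. The result is
\[
\int_0^1\!\!\int_{\BB_\rho}|u_L|^4|v|^2\ls\rho^{-4}L\,\la_*^4(NL)^2\,\frac\rho N\gamma^\delta(1+\la)^{2.9}\|f_L\|_2^4\|g\|_2^2\ls\gamma^\delta N^4\min(\la,\la^{-0.1})\|f_L\|_2^4\|g\|_2^2 .
\]
We sum in $L$ by the triangle inequality in $L^4(|v|^2dx\,dt)$. Since $\la=N\rho/L$, we can then sum in $\rho$ by Young's inequality.
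\end{proof}

\subsection{The linear estimate}

\begin{proof}[Proof of \eqref{Lp}]
Let $u$ be a free solution of unit mass with $z\approx N$ and $\nu\approx L$. Put $[u]_p=N^{5/p-3/2}\|u\|_{L^p([0,1]\times\BB_\rho)}$. If $\la<c_0$, then \eqref{lev3} for fixed $\varpi$ and \eqref{sph} give $[u]_p^p\ls\la^3$ for $4<p\le6$.

Let $\la\ge c_0$, and assume also that $\al\approx\al_0$ on the modes of $u$. Then $|W|^2\ls\al_0$ by \eqref{weyl}. So \eqref{lev2} and \eqref{sph} give
\begin{equation}\label{sub}
[u]_p^p\ls\la^{14/3-p}\al_0^{(p-p_1)/2}L^{(6-p)/4}\qquad(p_1<p\le6).
\end{equation}
For $p=6$ this gains powers of $\la^{-1}$ and $\al_0$. We claim that, for some $p_2<6$,
\begin{equation}\label{p2}
[u]_{p_2}\ls(\la/\al_0)^C .
\end{equation}

Use the measure $N^5dx\,dt$, and let $\mathfrak m(B)$ be the measure of the set where $\la N^{-3/2}|u|\ge1/B$. This set is empty unless $B\gtrsim1$. If $B\ge L^{1/4+\e}$, then \eqref{sub} with a fixed $p\in(p_1,6)$ gives $\mathfrak m(B)\ls\la^CB^{p+(6-p)/(1+4\e)}$, and this exponent is less than $6$.

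If $1\ll B\le L^{1/4+\e}$, we apply Lemma \ref{large} to $f\mapsto\la N^{-3/2}e^{it\Delta}f$, with smooth cutoffs in $\nu$, $z$ and $\al$. By the addition theorem, the kernel of $TT^*$ is a sum like $K$ with the extra factor $\la^2N^{-3}\nu P_\ell(\cos\vartheta)/(2\pi rr')$, where $\vartheta$ is the angle between the two points. For $\vartheta\le\pi/2$, the Mehler--Dirichlet formula
\begin{equation}\label{MD}
P_\ell(\cos\vartheta)=\frac{\sqrt2}\pi\int_0^\vartheta\frac{\cos\nu\varphi\;d\varphi}{\sqrt{\cos\varphi-\cos\vartheta}}
\end{equation}
writes $P_\ell$ as a superposition of the $e^{\pm i\nu\varphi}$ with bounded total mass. The case $\vartheta>\pi/2$ follows by parity. So \eqref{K3} provides the kernel hypothesis with $\tau\approx\al_0B^{-2}$.

For the local hypothesis, note that \eqref{expand} defines a solution of the free equation on all of $\R^3$. Let $|Q|=1/N$. By \eqref{size} and \eqref{sieve}, $u$ and $N^{-1}\partial_ru$ have norm $O((N\al_0)^{-1/2})$ in $L^2(3Q\times\{|x|<2\})$. Multiply $u$ by a cutoff, radial in $x$, which is adapted to this set. The product solves the free equation with a source of size $O(\al_0^{-1/2})$ in $L^1_tL^2_x$. The Euclidean Strichartz estimate gives $\|u\|_{L^{10/3}(Q\times\BB)}\ls\al_0^{-1/2}$. So we may take $p=10/3$ and $D\ls\la\al_0^{-1/2}B^{O(\e)}$. Hence $\mathfrak m(B)\ls(\la/\al_0)^CB^{16/3+O(\e)}$. Bounded $B$ are covered by monotonicity, and \eqref{p2} follows.

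Interpolate \eqref{p2} with \eqref{sub} at $p=6$. For $p_0<6$ close to $6$ we get $[u]_{p_0}\ls(\al_0/\la)^c$. For fixed $\la$, different $L$ correspond to disjoint shells. We can therefore sum in $L$, and then in $\la$ and $\al_0$. This proves \eqref{Lp} for $p=p_0$. Bernstein's inequality gives the case $p=\infty$, and interpolation gives the rest.
\end{proof}

\subsection{The spaces}
We use the standard bounds
\begin{equation}\label{PN}
|P_N(x,y)|\ls N^3\langle N(x-y)\rangle^{-10},\qquad\|\nabla P_Nf\|_q\ls N\|P_Nf\|_q\quad(q=2,\infty),
\end{equation}
and the Bernstein inequalities which follow from them. From now on $|I|\le1$. For a right-continuous $u:I\to L^2$, let $\|u\|_{V^2}$ be the supremum norm plus the $2$-variation of $e^{-it\Delta}u(t)$. Set
\[
\|u\|_{Y^1(I)}^2=\sum_NN^2\|P_Nu\|_{V^2}^2,\qquad\|G\|_{\cN(I)}^2=\sum_NN^2\sup_{\|v\|_{V^2}\le1}\Big|\int_I\langle G,P_Nv\rangle\,dt\Big|^2 .
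\]
The space $Y^1(I)$ consists of the $u\in C(I;H^1_0)$ of finite norm. Free solutions satisfy $\|e^{it\Delta}f\|_{Y^1}\ls\|f\|_{H^1}$. Testing against step functions shows that the Duhamel integral of $G$ has $Y^1$ norm $\ls\|G\|_\cN$.

We need three facts from Hadac--Herr--Koch \cite[Section 2]{HHK} about $V^2$ and the atomic spaces $U^q$ adapted to $e^{it\Delta}$.
\begin{itemize}
\item An $L^q_t$ estimate for free solutions extends to $U^q$, and $V^2\subset U^q$ for $q>2$.
\item A linear operator with norm $C_1$ on $U^2$ and norm $C_2\ge C_1$ on $U^q$, $q>2$, has norm $\ls C_1(1+\log(C_2/C_1))$ on $V^2$.
\item The part of $u$ at modulation $\ge\mu$ has $L^2_{t,x}$ norm $\ls\mu^{-1/2}\|u\|_{V^2}$.
\end{itemize}
In particular \eqref{Lp} holds with the $V^2$ norm on the right. Moreover, for $N\le M$ and a smaller $\delta$,
\begin{equation}\label{keyV}
\|P_Nu\|_{L^4(I\times\BB;\,|P_Mv|^2dx\,dt)}\ls\Big(\frac NM+\frac1N\Big)^\delta N\|P_Nu\|_{V^2}\|P_Mv\|_{V^2}^{1/2}.
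\end{equation}
Indeed, for free $v$, \eqref{key} extends to $u\in U^4\supset V^2$. Let $N\|P_Nu\|_{V^2}=1$. The map $v\mapsto|P_Nu|^2P_Mv\in L^2$ then has norm $\ls(N/M+1/N)^{\delta/2}$ on $U^2$. Its norm on $U^6$ is $\ls\min(M/N,N)^{2/3}$: use either three $L^6$ estimates, or $\|P_Nu\|_{L^6_tL^\infty_x}\ls N^{1/6}$. The second fact gives \eqref{keyV}.

Finally, let $\beta(u)=\sup_NN^{-1/2}\|P_Nu\|_{L^\infty(I\times\BB)}$ and $G=(\sum_NN^2|P_Nu|^6)^{1/6}$. As in Hedberg's inequality, $|u|\le\sum_N\min(N^{1/2}\beta,N^{-1/3}G)\ls\beta^{2/5}G^{3/5}$. With the $L^6$ estimate this gives
\begin{equation}\label{refined}
\|u\|_{L^{10}(I\times\BB)}\ls\beta(u)^{2/5}\|u\|_{Y^1(I)}^{3/5}\ls\|u\|_{Y^1(I)}.
\end{equation}

\section{Local well-posedness and stability theory}

In this section $K\ge2$ denotes a number, $\tilde u$ stands for $u$ or $\bar u$, and the positive constants $\delta,\theta$ may decrease from line to line. Put
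\[
D_K(u_1,u_2)=\sup_{1/K\le N/N'\le K}\|P_Nu_1\,P_{N'}u_2\|_{L^5(I\times\BB)}\ls\|u_1\|_{L^{10}}\|u_2\|_{L^{10}} .
\]

\begin{prop}[Refined nonlinear estimate]\label{nonlin}
If $\|u_j\|_{Y^1(I)}\le1$ for $1\le j\le5$, then
\begin{equation}\label{N1}
\Big\|\prod_{j=1}^5\tilde u_j\Big\|_{\cN(I)}\ls K^{-\delta}+K^C\big(|I|^{1/4}+D_K(u_1,u_2)^\theta\big).
\end{equation}
Consequently, if $\|u_j\|_{Y^1}\le A$ for $j\le4$, then
\begin{equation}\label{N2}
\Big\|\prod_{j=1}^5\tilde u_j\Big\|_{\cN(I)}\ls_A\big(|I|+\|u_1\|_{L^{10}(I\times\BB)}\big)^\theta\|u_5\|_{Y^1(I)}.
\end{equation}
\end{prop}

\begin{proof}
We must sum the integrals $\mathcal J=|\iint\tilde v_0\tilde v_1\cdots\tilde v_5|$. Here $v_0$ is a test function at frequency $N_0$, and $v_1,\dots,v_5$ are dyadic pieces of the five functions, ordered so that $N_1\ge\dots\ge N_5$. Put $a_0=N_0^{-1}\|v_0\|_{V^2}$, $a_j=N_j\|v_j\|_{V^2}$ and $\gamma_j=N_j/N_1+1/N_j$. Each of these six sequences $a_j$ is square summable in its frequency. We claim that
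\begin{equation}\label{dyadic}
\mathcal J\ls\min\Big(\frac{N_0}{N_1},\frac{N_1}{N_0}\Big)^\delta\prod_{j=2}^5\gamma_j^\delta\prod_{j=0}^5a_j .
\end{equation}
In proving this we may assume that all $a_j=1$.

\step{Case 1:} $N_2\le N_0\ls N_1$. Apply H\"older's inequality to $v_2,\dots,v_5$ in $L^4(|v_0v_1|\,dx\,dt)$. By Cauchy--Schwarz and \eqref{keyV}, $\mathcal J\ls(N_0/N_1)\prod_{j\ge2}\gamma_j^\delta$. This bound in fact holds for all $N_0\ge N_2$.

\step{Case 2:} $N_0<N_2$. The same argument with the weight $|v_1v_2|$ gives $\mathcal J\ls N_0^2(N_1N_2)^{-1}\prod_{j\ge3}\gamma_j^\delta$. The first factor is at most $(N_0/N_1)^{1/2}\gamma_2^{1/2}$.

\step{Case 3:} $N_0\gg N_1$. Extend the functions by zero outside $I$, and split each at modulation $cN_0^2$. The term with six low modulations vanishes. A low modulation part is an average of the functions $e^{is\Delta}v_j(t-s)$. So for $j\ge1$ both parts obey the bounds
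\[
\|v_j\|_{L^\infty L^2}\ls N_j^{-1},\qquad\|v_j\|_{L^6L^\infty}\ls N_j^{1/6},\qquad\|v_j\|_{L^8L^\infty}\ls N_j^{1/4}.
\]
For the product $G$ of the last five factors we use $\|P_{N_0}G\|_2\ls N_0^{-1}\|\nabla G\|_2$. By \eqref{PN}, the gradient costs at most $N_1$.

If $v_0$ or $v_1$ has high modulation, put it in $L^2L^2$, the other of the two in $L^\infty L^2$, and the rest in $L^8L^\infty$. If some $v_j$ with $j\ge2$ has high modulation, its $L^2L^\infty$ norm is $\ls N_0^{-1}N_j^{1/2}$. Then put $v_0,v_1$ in $L^\infty L^2$ and the other three in $L^6L^\infty$. In all cases $\mathcal J\ls(N_1/N_0)\prod_{j\ge2}(N_j/N_1)^{1/6}$. This proves \eqref{dyadic}.

\smallskip
The bound \eqref{dyadic} is summable by Schur's test. The terms with $N_0/N_1\notin[1/K,K]$, or with some $\gamma_j\le2/K$, sum to $O(K^{-\delta})$. In the other terms, each $N_j$ with $j\ge2$ is $\le K$ or $\ge N_1/K$, so there are $O(\log^5K)$ terms for each $N_1$.

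If $N_5\le K$, repeat Case 1 or 2, estimating $v_5$ by $\|v_5\|_{L^4L^\infty}\ls|I|^{1/4}K^{1/2}$. Otherwise all frequencies are within a factor $K$ of $N_1$. Then put the product of the pieces of $u_1$ and $u_2$ in $L^3$, and the other four factors in $L^6$. Interpolating $L^3$ between $L^{p_0/2}$ and $L^5$ gives $\mathcal J\ls K^CD_K^\theta a_0a_j$, where $v_j$ is the piece of $u_3$. In both situations Cauchy--Schwarz sums the result, and \eqref{N1} follows. Optimizing in $K$ gives \eqref{N2}.
\end{proof}

A \emph{solution} on a compact interval $I$ is a function in $Y^1(I)$ which satisfies Duhamel's formula. Note that $F(u)\in L^2(I\times\BB)$ by \eqref{refined}.

\begin{prop}[Local theory]\label{local}
Solutions are unique and conserve mass and energy. Moreover:
\begin{enumerate}
\item Suppose $\|u_0\|_{H^1}\le A$, $0\in I$ and $|I|+\|e^{it\Delta}u_0\|_{L^{10}(I\times\BB)}\le\eta\le\eta_0(A)$. Then there is a solution on $I$, and $\|u-e^{it\Delta}u_0\|_{Y^1(I)}\ls_A\eta^\theta$.
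\item Every solution satisfies $\|u\|_{Y^1(I)}\le C(E(u),\|u\|_{L^{10}(I\times\BB)})$. A solution on $[0,T)$, $T<\infty$, with finite $L^{10}$ norm extends past $T$.
\item Suppose $(i\partial_t+\Delta)w=F(w)+e$ on $I\ni0$, $\|w\|_{Y^1(I)}\le A$, and $\|e\|_{\cN(I)}+\|w(0)-u_0\|_{H^1}\le\eta\le\eta_1(A)$. Then there is a solution $u$ on $I$ with data $u_0$, and $\|u-w\|_{Y^1(I)}\ls_A\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
For $u,w$ of $Y^1$ norm $O(A)$, \eqref{N2} gives
\begin{equation}\label{lip}
\|F(u)-F(w)\|_\cN\ls_A(|I|+\|u\|_{L^{10}}+\|w\|_{L^{10}})^\theta\|u-w\|_{Y^1}.
\end{equation}
This gives uniqueness. It also shows that the Duhamel map is a contraction on the ball of radius $C(A)\eta^\theta$ about $e^{it\Delta}u_0$, which is (1). For (3), cut $I$ into $O_A(1)$ short intervals on which $\|w\|_{L^{10}}$ is small, and run the contraction near $w$ on each of them in turn.

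For conservation of energy, let $P=P_{\le N}$. The change of $E(Pu)$ over an interval is, up to sign,
\[
\int\operatorname{Im}\big\langle F(Pu)-PF(u),\,-\Delta Pu+PF(u)\big\rangle\,dt .
\]
Since $Pu\to u$ in $Y^1$, the first entry tends to zero in $\cN$ and in $L^2_{t,x}$. So the integral tends to zero. Conservation of mass is immediate from $F(u)\in L^2_{t,x}$.

For (2), let $A=1+\sup_t\|u\|_{H^1}$. Cut $I$ into intervals $[t_1,t_2]$ whose length, and on which the $L^{10}$ norm of $u$, are small in terms of $A$. By \eqref{N2}, the bound $\|u\|_{Y^1([t_1,t])}\le C_1A$ implies $\|u\|_{Y^1([t_1,t])}\le C_2A$, where $C_1\gg C_2$ are absolute constants. By (1) and the compactness of $u(I)$ in $H^1$, $u$ has norm at most $C_2A$ on all intervals of some fixed positive length. Advancing $t$ by this length at each step gives the bound on $[t_1,t_2]$. Finally, a function with bounded $Y^1$ norm up to $T$ has a limit in $H^1_0$ at $T$, and (1) continues it.
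\end{proof}

\section{Euclidean profiles}

\begin{thm}[GWP on $\R^3$, \cite{CKSTT}]\label{euclid}
For $\phi\in\dot H^1(\R^3)$, the equation $(i\partial_t+\Delta)v=|v|^4v$ has a solution $v\in C(\R;\dot H^1)\cap L^{10}(\R\times\R^3)$ with $v(0)=\phi$ and constant energy. There is $\phi_+\in\dot H^1$ such that $\|v(t)-e^{it\Delta}\phi_+\|_{\dot H^1}\to0$ as $t\to+\infty$.
\end{thm}

This solution is unique among distributional solutions in $L^\infty\dot H^1\cap L^{10}$. Indeed, the difference of two such solutions has zero data and a source in $L^2_{t,x}$. It therefore lies in $L^{10/3}_{t,x}$ on bounded intervals, and the Strichartz estimate in that space shows that it vanishes. By odd reflection, existence, uniqueness and scattering also hold in $\dot H^1_0$ of a half-space.

A \emph{frame} is a sequence $(N_n,x_n)$ with $N_n\to\infty$ and $x_n\in\BB$. After passing to a subsequence, the domains $N_n(\BB-x_n)$ converge to a domain $\Omega$, which is $\R^3$ or a half-space. We extend functions on $\BB$ by zero and put
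\[
G_nf(y)=N_n^{-1/2}f(x_n+y/N_n).
\]
Since $C_c^\infty(\Omega)$ is dense, each $\phi\in\dot H^1_0(\Omega)$ is the strong limit of $G_n\phi_n$ for some $\phi_n\in H^1_0(\BB)$. We call $(\phi_n)$ a \emph{profile} with limit $\phi$.

\begin{lem}[Euclidean limit]\label{limit}
Let $u_n$ be solutions of \eqref{NLS} which are bounded in $Y^1([0,TN_n^{-2}])$, and suppose $G_nu_n(0)\rightharpoonup\phi$ in $\dot H^1(\R^3)$. Let $v$ be the solution on $\Omega$ with data $\phi$. If $s_n\to s$ in $[0,T]$, then $G_nu_n(s_nN_n^{-2})\rightharpoonup v(s)$. The convergence is strong if it is strong at time $0$. The same statements hold for the linear equation.
\end{lem}

\begin{proof}
The rescaled solutions are bounded in $L^\infty\dot H^1\cap L^{10}$. Their time derivatives are bounded in $H^{-1}$ on compact subsets of $\Omega$. So a subsequence converges weakly in $\dot H^1$, uniformly in time, and the limit vanishes outside $\Omega$. By Rellich's theorem it solves the equation on $\Omega$, so it equals $v$.

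If the data converge strongly, then $E(u_n)\to E(\phi)=E(v(s))$. Both terms of the energy are weakly lower semicontinuous. Hence the $\dot H^1$ norms converge at the times $s_n$.
\end{proof}

\begin{lem}[Extinction]\label{ext}
Let $(\phi_n)$ be a profile and let $\tau_n\to0$. Then
\[
\lim_{T\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}\phi_n\|_{L^{10}([TN_n^{-2},\tau_n]\times\BB)}=0 .
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{decay}
N^{-3}\sup_{x,y}|e^{it\Delta}P_N(x,y)|\to0\qquad\text{as}\quad|t|+(N^2|t|)^{-1}\to0 .
\end{equation}
The kernel is $O(N^3)$ and its gradient is $O(N^4)$. At the cost of an error $O(\eta)$ we may thus assume $|x|,|y|\ge\eta/N$. Decompose the kernel smoothly into parts with $\nu\approx L$, and put $\la_x=N|x|/L$. By \eqref{weyl} and \eqref{forb},
\[
N^{-3}\sum_{z\approx N,\ \nu\approx L,\ \al\le\al_0}\frac{\nu\,\psi_\w(|x|)^2}{|x|^2}\ls\begin{cases}\al_0\la_x^{-2},&\la_x\gtrsim1,\\ 2^{-L}\ls\la_x/\eta,&\la_x\ll1.\end{cases}
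\]
By Cauchy--Schwarz, the parts in which $\la_x$ or $\la_y$ lies outside $[\eta',1/\eta']$ contribute $O(\eta)$ if $\eta'$ is small. In the remaining $O(|\log\eta'|)$ parts, the modes with $\al\ls\al_0$ contribute $O(\eta)$ if $\al_0$ is small. What is left tends to zero by \eqref{MD} and \eqref{K2}. This proves \eqref{decay}.

By \eqref{refined} and density we may assume $G_n\phi_n=\phi\in C_c^\infty(\Omega)$. Bernstein's inequality gives $N^{-1/2}\|e^{it\Delta}P_N\phi_n\|_\infty\ls_\phi\min(N/N_n,N_n/N)$. For $N$ comparable to $N_n$ we use instead \eqref{decay} and $\|\phi_n\|_1\ls_\phi N_n^{-5/2}$. So $\beta(e^{it\Delta}\phi_n)$ is small on the given interval, and \eqref{refined} applies.
\end{proof}

\begin{prop}[Nonlinear profiles]\label{profile}
Let $(\phi_n)$ be a profile, and let $\tau_n\to0$ with $N_n^2\tau_n\to\infty$. For large $n$, the solution $U_n$ with data $\phi_n$ exists on $[0,\tau_n]$, with $Y^1$ norm bounded independently of $n$. Moreover,
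\begin{equation}\label{tail}
\lim_{T\to\infty}\limsup_{n\to\infty}\|U_n\|_{L^{10}([TN_n^{-2},\tau_n]\times\BB)}=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $v$ be the solution on $\Omega$ whose data is the limit $\phi$, and fix $T$. For $g\in C_c^\infty(\Omega)$, Sobolev's inequality gives $\|e^{it\Delta}G_n^{-1}g\|_{L^{10}_x}\ls_gN_n^{1/5}$. The set $v([0,T])$ is compact. So there is $s_0>0$ such that the free evolution of any profile with limit in this set has small $L^{10}$ norm on $[0,s_0N_n^{-2}]$ for large $n$. Apply Proposition \ref{local}(1) and Lemma \ref{limit} alternately, $\lceil T/s_0\rceil$ times. This shows that $U_n$ is bounded in $Y^1([0,TN_n^{-2}])$, and that $G_nU_n(TN_n^{-2})\to v(T)$ strongly.

Let $(\phi_n^+)$ be a profile with limit $\phi_+$. By the linear case of Lemma \ref{limit},
\[
\lim_n\|U_n(TN_n^{-2})-e^{iTN_n^{-2}\Delta}\phi_n^+\|_{\dot H^1}=\|v(T)-e^{iT\Delta_\Omega}\phi_+\|_{\dot H^1}.
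\]
This tends to zero as $T\to\infty$. By Lemma \ref{ext} and \eqref{refined}, the free evolution of $U_n(TN_n^{-2})$ therefore has arbitrarily small $L^{10}$ norm up to time $\tau_n$, if $T$ and then $n$ are large. Proposition \ref{local}(1) gives both conclusions.
\end{proof}

\begin{lem}[Almost orthogonality]\label{orth}
Let $U_n$ be as in Proposition \ref{profile}. Let $w_n$ be solutions which are bounded in $Y^1([0,\tau_n])$ and satisfy $G_nw_n(0)\rightharpoonup0$. Then
\[
\|F(U_n+w_n)-F(U_n)-F(w_n)\|_{\cN([0,\tau_n])}\to0 .
\]
\end{lem}

\begin{proof}
Every term contains both $U_n$ and $w_n$. By \eqref{N1}, it suffices to show $D_K(U_n,w_n)\to0$ for each $K$. By \eqref{tail} we may restrict to $[0,TN_n^{-2}]$. Interpolating $L^5$ between $L^3$ and $L^\infty$, it suffices to show that
\[
N^{-1/2}|P_NU_n(t,x)|\cdot N'^{-1/2}|P_{N'}w_n(t,x)|\to0
\]
along any sequence $(t,x,N,N')$ with $t\le TN_n^{-2}$ and $1/K\le N/N'\le K$. Both factors are bounded. By Lemma \ref{limit}, along a subsequence $G_nU_n(t)$ converges strongly in $L^6$ and $G_nw_n(t)\rightharpoonup0$. Suppose that the first factor stays away from zero. Then \eqref{PN} forces $|\log(N/N_n)|$ and $N_n|x-x_n|$ to be bounded. In that case the second factor tends to zero, by \eqref{PN} and Rellich's theorem.
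\end{proof}

\section{Proof of the main theorem}

Let $\mathcal S(E,\tau)$ be the supremum of $\|u\|_{L^{10}(I\times\BB)}$ over all solutions with $E(u)\le E$ on compact intervals with $|I|\le\tau\le1$. By subdividing intervals, we see that its finiteness does not depend on $\tau$. Put
\[
E_{\max}=\sup\{E:\mathcal S(E,1)<\infty\}.
\]
By Proposition \ref{local}(2), solutions of energy at most $E<E_{\max}$ are global and uniformly bounded in $Y^1$ on unit intervals. Lipschitz dependence then follows from \eqref{lip} by subdivision. So Theorem \ref{main} reduces to the following statement.

\begin{thm}
$E_{\max}=+\infty$.
\end{thm}

\begin{proof}
Suppose not. Then there are solutions $u_n$ on intervals $I_n$ with
\[
\limsup E(u_n)\le E_{\max},\qquad|I_n|\to0,\qquad\|u_n\|_{L^{10}(I_n\times\BB)}\to\infty .
\]
Let $I_n'$ be the initial part of $I_n$ on which the $L^{10}$ norm equals $1$. By Proposition \ref{local}(2), $u_n$ is bounded in $Y^1(I_n')$. The frequencies below $|I_n|^{-1/10}$ contribute $o(1)$ to this $L^{10}$ norm. Applying \eqref{refined} to the other frequencies, we find a frame $(N_n,x_n)$ and times $t_n\in I_n'$ with
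\[
N_n^{-1/2}|P_{N_n}u_n(t_n,x_n)|\gtrsim1 .
\]
Translate time so that $t_n=0$. The $L^{10}$ norm of $u_n$ on $I_n\cap[0,\infty)$ still tends to infinity. Choose $\tau_n\to0$ with $\tau_n\ge|I_n|$ and $N_n^2\tau_n\to\infty$.

Along a subsequence $G_nu_n(0)\rightharpoonup\phi\in\dot H^1_0(\Omega)$, and $\phi\ne0$ by \eqref{PN} and Rellich's theorem. Let $(\phi_n)$ be a profile with limit $\phi$, and let $U_n$ be as in Proposition \ref{profile}. Let $w_n$ be the solution with data $u_n(0)-\phi_n$. Weak convergence and the Brezis--Lieb lemma give
\[
E(w_n)=E(u_n)-E(\phi)+o(1)\le E_{\max}-\tfrac12E(\phi)
\]
for large $n$. So $w_n$ is global and bounded in $Y^1([0,1])$.

By Lemma \ref{orth}, $U_n+w_n$ solves \eqref{NLS} on $[0,\tau_n]$ up to an error which tends to zero in $\cN$. Its initial value is $u_n(0)$. By Proposition \ref{local}(3) and uniqueness, $u_n$ is bounded in $Y^1(I_n\cap[0,\infty))$. By \eqref{refined}, this is a contradiction.
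\end{proof}

\section{Proof of Proposition \ref{level}}

\begin{lem}[Small angular momentum]\label{centre}
If $\la\ge c_0$, $1\ll B\ls N^{1/4+\e}$ and $L\le B^{2+\e}$, then
\[
N^3|E_B|\ls\la^2B^{4+O(\e)}(1+\la B^4/N)^2 .
\]
\end{lem}

\begin{proof}
Note that $N\gtrsim B^{4-O(\e)}$. With a large constant $C_1$, set
\[
B_1=B^{1+\e},\qquad\Lambda=C_1B_1^2(1+B_1^2L/N)\ls B^{2+O(\e)},\qquad P=1+\Lambda\rho\ls B^{O(\e)}(1+\la B^4/N).
\]
Group the values of $k$ into intervals of length $\Lambda$, called \emph{blocks}. By \eqref{zeros}, $z$ varies by $O(\Lambda)$ in a block.

\step{Step 1: Flattening.}
Let $A_k^2=\sum_{2n+\ell=k}|a_\w|^2$. At most $NB^{-3}$ values of $k$ have $A_k^2>B^3/N$. By \eqref{cluster} they contribute $O(B^{-3/2})$ to $W$, and we discard them. Each block now has mass $\sum A_k^2\ls\Lambda B^3/N$. Sort the blocks into $O(\log B)$ classes by the dyadic size of their mass, with all masses below $\Lambda/N$ in one class. It suffices to treat one class, and to bound the set $S$ where $|U|^2\ge NLB_1^{-2}$. So we assume that there are $O(J)$ blocks, each of mass $O(1/J)$, where $J\le N/\Lambda$.

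\step{Step 2: A variance bound.}
Call $G$ a \emph{fluctuation} if
\[
G(t)=\sum g_{\w\w'}a_\w\bar a_{\w'}e^{-it(z^2-z'^2)},\qquad|g_{\w\w'}|\ls1,
\]
where the sum is over $\w\ne\w'$ with the same $\nu$ and in the same block. We claim that, on every unit interval,
\begin{equation}\label{var}
\int|G|^2dt\ls B^{O(\e)}/J .
\end{equation}
By \eqref{zeros}, $z^2-z'^2=\frac{\pi^2}4(k^2-k'^2)+O(B^{O(\e)})$. So the integral is $\ls B^{O(\e)}\sum_mR(m)^2$, where $0<|m|\ls N\Lambda$ and $R(m)$ is the sum of $A_kA_{k'}$ over pairs in a common block with $k^2-k'^2=m$.

The number of such pairs is at most $d_\Lambda(m)$, the number of positive divisors of $m$ not exceeding $\Lambda$. By Cauchy--Schwarz, the $m$ with $d_\Lambda(m)\le B^\e$ contribute $O(B^\e/J)$ to $\sum R(m)^2$. For every integer $s\ge1$,
\[
\sum_{1\le m\le X}d_\Lambda(m)^s\le X\sum_{q\le\Lambda^s}\frac{d(q)^s}q\ls_sX(\log\Lambda)^{2^s},
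\]
where $d$ is the divisor function. So there are $O(N\Lambda B^{-100})$ other values of $m$. Each has $R(m)\le\Lambda B^3/N$, and together they contribute $O(1/N)$. This proves \eqref{var}.

\step{Step 3: The times at which $U$ is large.}
Take an even Schwartz function $\varphi\ge0$ with $\operatorname{supp}\hat\varphi\subset[-1,1]$ and $\varphi\ge1$ on a large fixed interval about $0$. For a block $\kappa$ with a typical frequency $z_\kappa$, let $\varphi_\kappa(z)=\sum_\pm\varphi((z\pm z_\kappa)/\Lambda)$. Let $U_\kappa$ be the part of $U$ in this block, and let $\tilde U_\kappa$ have the coefficients $a_\w/\varphi_\kappa(z)$. Then $U_{\kappa,\nu}=\varphi_\kappa(\sqrt{H_\nu})\tilde U_{\kappa,\nu}$.

By finite speed of propagation for $\cos(s\sqrt{H_\nu})$, the kernel of this operator vanishes for $|r-r'|>1/\Lambda$. By \eqref{cluster} and the decay of $\varphi$, $\sum_{\nu\approx L}\sum_n\varphi_\kappa(z)^2\psi_\w(r)^2\ls L\Lambda$. Cauchy--Schwarz now gives
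\[
|U(t,r)|^2\ls JL\Lambda\sum_{\kappa,\nu}\int_{|r'-r|\le1/\Lambda}|\tilde U_{\kappa,\nu}(t,r')|^2dr' .
\]
For $r\in I_\rho$, the range of integration lies in one of $O(P)$ fixed intervals of length at most $3/\Lambda$. By \eqref{size}, the mass of $\psi_\w$ in such an interval is
\[
\ls\Lambda^{-1}(1+\Lambda L/N)^{1/2}\ls C_1^{-1/2}B_1^{-2}.
\]
Separating the diagonal terms, we get $|U(t,r)|^2\ls JL\Lambda B_1^{-2}(C_1^{-1/2}+|G_i(t)|)$ for one of $O(P)$ fluctuations $G_i$. Recall that $J\Lambda\le N$. So if $C_1$ is large and $(t,r)\in S$, then $|G_i(t)|\gtrsim N/(J\Lambda)$ for some $i$.

Cut time into intervals $Q$ of length $P/(N\Lambda)\ge\rho/N$. Let $\cA$ be the union of those which meet the time projection of $S$. The function $G_i'/(N\Lambda)$ is also a fluctuation. So Sobolev's inequality and \eqref{var} give $\sum_Q\sup_Q|G_i|^2\ls N\Lambda B^{O(\e)}/J$. Hence
\[
|\cA|\ls B^{O(\e)}P^2J\Lambda^2N^{-2}.
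\]

\step{Step 4: Conclusion.}
For each $Q\subset\cA$ take a Schwartz majorant of $1_{3Q}$ with Fourier support in $[-c/|Q|,c/|Q|]$, and let $w$ be their sum. Then $\int w\ls|\cA|$ and $w\ls\langle t\rangle^{-2}$. For fixed $\nu$, nonadjacent blocks are orthogonal in $L^2(w\,dt)$. By \eqref{weyl}, $\sum_\kappa\int_{\tilde I_\rho}\mathbf e[U_\kappa]\,dr\ls\rho(1+|G|)$ for a fluctuation $G$. So \eqref{flux1} and \eqref{var} give
\[
\int_\cA\int_{I_\rho}|U|^2\ls\la\rho\int w(1+|G|)\,dt\ls\la\rho\big(|\cA|+B^{O(\e)}(|\cA|/J)^{1/2}\big)\ls\la\rho B^{O(\e)}P^2\Lambda/N .
\]
By Chebyshev's inequality, $N^3|S|\ls\la^2B^{2+O(\e)}P^2\Lambda$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Let $\la\ge c_0$. By \eqref{flux2} we always have
\begin{equation}\label{triv}
N^3|E_B|\ls\la^2NB^2 .
\end{equation}
This proves \eqref{lev2} for $B\ge N^{1/4+\e}$, and it settles bounded $N$. By monotonicity we may assume $1\ll B\ls N^{1/4+\e}$.

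\step{Case 1:} $L\ge B^{2+\e}$. Apply Lemma \ref{large} to $a\mapsto W$, with a smooth cutoff in $(\nu,z)$ and the measure $N^3dr\,dt$. By \eqref{K3} and \eqref{flux2}, we can take $\tau\approx B^{-8/3}$, $p=2$ and $D^2\ls\la^2Nt_0$. So $N^3|E_B|\ls\la^2B^{14/3+O(\e)}$.

\step{Case 2:} $L\le B^{2+\e}$. Lemma \ref{centre} and \eqref{triv} give
\[
N^3|E_B|\ls\la^2B^{O(\e)}\big(B^4+\min(\la^2B^{12}N^{-2},\,NB^2)\big).
\]
By taking geometric means, the minimum is at most $\la^{4/3}B^{26/3}N^{-1}\ls\la^{4/3}B^{14/3+O(\e)}$. It is also at most $\la^{2/3}B^{16/3}$.

\smallskip
For small $\e$, the two cases prove \eqref{lev2} and the bound for $|E_B|$ in \eqref{lev1}. To bound $|E_B'|$, note that the equation for $\psi_\w$ gives $N^{-2}|\partial_r^2W|\ls|W_1|+|W_2|$ on $I_\rho$, where $W_1,W_2$ have the same form as $W_0:=W$. So $|W(t,r)|\ls N\sum_i\int|W_i(t,r')|\,dr'$, the integral being over a subinterval of $I_\rho$ of length $\approx1/N$ which contains $r$. Therefore
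\[
B^{-1}|E_B'|\ls N\sum_{i=0}^2\iint_{|W_i|\ge c/B}|W_i|\ls N^{-2}\la^{10/3}B^{3.7},
\]
which completes \eqref{lev1}.

Now let $\la<c_0$. If $L>N^{1/2}$, then \eqref{lev3} is immediate from \eqref{forb}. Otherwise fix $\nu$. Bourgain \cite{B89} proved that
\[
\Big\|\sum_{1\le k\le N}c_ke^{ik^2t}\Big\|_{L^q(0,2\pi)}\ls_qN^{1/2-2/q}\|c\|_{\ell^2}\qquad(q>4).
\]
The error in the second formula of \eqref{zeros} is now bounded. Expanding its exponential in a power series, we get the same estimate on $[0,1]$ for $\sum_nc_ne^{-itz^2}$. Finally use $\sup_{I_\rho}|U_\nu|\ls\int_{I_\rho}(\rho^{-1}|U_\nu|+|\partial_rU_\nu|)\,dr$, Minkowski's inequality and \eqref{forb}, and sum in $\nu$.
\end{proof}

\section{Proof of Lemma \ref{kernel}}

We may assume $t>0$. Put $b_0=L/N$ and $m=\max(1,Nt)$. We use the coordinates $(z,b)$, with $\nu=zb$.

\step{Step 1: Decomposition.}
Take a smooth partition of unity in $b$, adapted to intervals $\cI$ whose length $b_0d$ is a small multiple of
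\[
\min\{b_0,\ 1-b,\ |b-r|+b_0L^{-2/3},\ |b-r'|+b_0L^{-2/3}\}.
\]
There are $O(1)$ intervals for each dyadic value of $d$. On each of them $\al$ is essentially constant, and $L^{-2/3}\ls d\ls\al^2$. By Lemma \ref{bessel}, on $\cI$ the product $f_\nu(zr)f_\nu(zr')$ is a sum of at most four terms $A(z,b)e^{izs(b)}$, where
\[
s=\epsilon_1\sigma_r+\epsilon_2\sigma_{r'},\quad\epsilon_i\in\{0,\pm1\},\qquad|(z\partial_z)^i(b_0d\,\partial_b)^jA|\ls d^{-1/2}.
\]
Here $\epsilon_1=0$ when part (2) of that lemma is used. Otherwise $r-b\gtrsim b_0d$ on $\cI$. The same holds for $\epsilon_2$ and $r'$. We absorb all cutoffs into $A$, and denote the contribution of one such term to $K$ by $K_\cI$.

On $\cI$, the function $|s''|$ is comparable to a constant, and $|s^{(i)}|\ls(b_0d)^{2-i}|s''|$ for $i\ge2$. This is clear unless $\epsilon_1\epsilon_2=-1$. In that case it follows from
\[
|s''|=\frac{|r^2-r'^2|}{RR'(R+R')},\qquad R=\sqrt{r^2-b^2},\quad R'=\sqrt{r'^2-b^2}.
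\]
We set
\[
\gamma=\sup_\cI|s''|+N^{-1}(b_0d)^{-2}\ls(b_0d^{1/2})^{-1}.
\]

\step{Step 2: Intervals with $\al^4\le m/N$.}
These do not occur in \eqref{K2}. In \eqref{K1} they have $\al^4\le t\ll1$ and $L\approx N$. Fix $n$ and consider the curve $\theta_\nu(z)=\pi n$. In the coordinates $(z,b)$, Lemma \ref{bessel}(1) gives $|(z\partial_z)^i(\al^2\partial_b)^j\theta|\ls N\al^3$. The relation $\theta_\nu'\approx\al$ then gives $|\partial_b\theta|\approx N\al$. By implicit differentiation along the curve, with primes denoting $d/d\nu$,
\[
|b'|+N|b''|\ls\al^2/N,\qquad z'=1+O(\al^2),\qquad|z''|\ls\al^2/N .
\]
So $(z^2)''\approx1$, while $|(zs(b))''|\ls(\al^4d^{-1/2}+\al^3)/N\ll t$. The total phase $\Psi$ therefore satisfies $|\Psi''|\approx t$.

Apply van der Corput's second derivative test on intervals of length $1/t$, followed by partial summation. For a compactly supported amplitude $a$ this gives
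\[
\Big|\sum_\nu a(\nu)e^{i\Psi(\nu)}\Big|\ls t^{1/2}\int|a|\,d\nu+t^{-1/2}\int|a'|\,d\nu .
\]
Our amplitude $2A/\theta_\nu'$ has size $\al^{-1}d^{-1/2}$, and a derivative costs $\al^2/(Nd)$. For each $\nu$ there are $O(Nd\al)$ values of $n$. Hence
\[
\frac{|K_\cI|}{N^2}\ls d^{1/2}\Big(t^{1/2}+\frac{\al^2}{t^{1/2}Nd}\Big)\ls d^{1/2}t^{1/2}+N^{-2/3}.
\]
The sum over these intervals is $\ls t^{3/4}+N^{-2/3}\log N$. They occur only if $\al_0\ls t^{1/4}$, and then $t^{3/4}\ls t/\al_0$. So their contribution obeys \eqref{K1}.

\step{Step 3: Poisson summation when $\al^4\ge m/N$.}
Write $\theta_\nu(z)=z\sigma_1(b)+\pi/4+e_1(z,b)$, where $e_1$ is a symbol of size $(N\al^3)^{-1}$. Apply Poisson's formula in $n$ and $\nu$. Since $dn=\theta_\nu'\,dz/\pi$, the normalizing factor of $\psi_\w$ cancels, and
\[
|K_\cI|\ls\sum_{j,j'\in\Z}\Big|\iint e^{i(-tz^2+z\Phi(b))}e^{2ije_1}A\,z\,dz\,db\Big|,\qquad\Phi=2j\sigma_1(b)+(2\pi j'+\varphi)b+s(b).
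\]
Each derivative of the original summand in $(\nu,n)$ costs at most $N^{3/2}$. So the terms with $|j|+|j'|\ge N^2$ are negligible, where we take $|\varphi|\le\pi$, as we may. Van der Corput's lemma bounds the $z$-integral by $t^{-1/2}$ times the total variation of its amplitude.

Suppose first that $\al|j|\ge Cm$. Since $\Phi-b\Phi'=2j\al+O(1)$, either $|\Phi|\gtrsim\al|j|$ on $\cI$ or $|\Phi'|\gtrsim\al|j|$ on $\cI$. In the first case each integration by parts in $z$ gains $N^{-1}$, and the term is negligible. In the second case each integration by parts in $b$ gains $|\Phi'|^{-1}+(N^2\al^6)^{-1}\ls|\Phi'|^{-1/4}$. So we gain a factor $|\Phi'|^{-10}$, whose sum over these $j,j'$ is $O(1/\al)$.

If $\al|j|\le Cm$, then $e^{2ije_1}$ is a bounded symbol, because $m\le N\al^4$. Put
\[
D=m\al^{-2}+\gamma,\qquad\delta=(D/N)^{1/2},\qquad\text{so that}\quad(Nb_0d)^{-1}\le\delta\ls1 .
\]
We have $|\Phi^{(i)}|\ls D(b_0d)^{2-i}$ for $i\ge2$. The operator $(1+\Phi'^2/\delta^2)^{-1}(1-iz^{-1}\delta^{-2}\Phi'\partial_b)$ fixes $e^{iz\Phi}$. Two integrations by parts with it gain $\langle\Phi'/\delta\rangle^{-2}$. Altogether,
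\begin{equation}\label{KS}
\frac{|K_\cI|}{NL}\ls\frac{d^{1/2}}{(N^2t)^{1/2}}\Big(\frac1\al+\Sigma\Big),\qquad\Sigma=\frac1{b_0d}\sum_{|j|\le Cm/\al}\ \sum_{j'}\int_\cI\langle\Phi'/\delta\rangle^{-2}db .
\end{equation}
Trivially $\Sigma\ls m/\al$. Summing in $d$ proves \eqref{K2}.

\step{Step 4: Counting the stationary terms.}
For \eqref{K1} we have $m=Nt$. The term $1/\al$ in \eqref{KS} contributes $O((N^2t)^{-1/2})$ for each of the $O(\log2L)$ intervals, which is acceptable. We split $\Sigma$ at $j_0=C\al/(b_0d^{1/2})$.

\step{Case 1:} $|j|\ge j_0$. This range is empty unless $X:=mb_0d^{1/2}\al^{-2}\gtrsim1$, and then $\delta\approx t^{1/2}/\al$. Here $|\Phi''|\approx|j|/\al$, so
\[
\sum_{j'}\int_\cI\langle\Phi'/\delta\rangle^{-2}db\ls\delta\,(b_0d+\al/|j|).
\]
The contribution to \eqref{KS} is
\[
\ls\frac{d^{1/2}t}{\al^2}+\frac{\log(2+X)}{Ld^{1/2}} .
\]
The first term sums to $O(t/\al)$ over $d\ls\al^2$. Summing over dyadic $\al\gtrsim\max(\al_0,t^{1/4})$ then gives $O(\min(t^{3/4},t/\al_0))$. If $\al\approx1$, the second term is $\approx tX^{-1}\log(2+X)$, which sums to $O(t)$. If $\al\ll1$, then $L\approx N$, and it sums to $O(N^{-2/3}\log N)$.

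\step{Case 2:} $|j|\le j_1:=\min(j_0,Cm/\al)$. Call this part $\Sigma_2$. Modulo $\pi$, $\Phi'$ equals $2j\arcsin b$ plus a quantity independent of $j$ and $j'$. Counting the terms of this progression for fixed $b$ gives
\[
\Sigma_2\ls(1+\delta/b_0)(1+j_1b_0).
\]
Note that $1+j_1b_0\ls d^{-1/2}$. So if $\delta\ls b_0$, the contribution is $O((N^2t)^{-1/2})$ for each interval. Otherwise $b_0\ll1$ and $\al\approx1$, and the contribution is
\begin{equation}\label{c1}
\ls L^{-1}(D/m)^{1/2}d^{1/2}(1+j_1b_0).
\end{equation}
If $\gamma\ls m$, this is $O(1/L)$.

If $\gamma\gg m$, we also have $\Sigma_2\ls m\delta/(\gamma b_0d)$. Indeed, if $|s''|\approx\gamma$, then $|\Phi''|\approx\gamma$ and $\Phi'$ varies by $O(1)$ on $\cI$, and we integrate in $b$ for each $j$. Otherwise $\gamma\approx N^{-1}(b_0d)^{-2}$, and the claim is the trivial bound $\Sigma_2\ls m$. So the contribution is also
\begin{equation}\label{c2}
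\ls L^{-1}(m/\gamma)^{1/2}d^{-1/2}.
\end{equation}
The geometric mean of \eqref{c1} and \eqref{c2} is $\ls L^{-1}(1+mb_0)^{1/2}\ls L^{-1}+(t/L)^{1/2}$. Its sum over the $O(\log2L)$ intervals is $\ls t+L^{-1}\log^2(2L)$. This proves \eqref{K1}. \qed

\end{document}
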